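\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{classthm}{Classification Theorem}
\newtheorem*{radthm}{Radius Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\NF}{\mathfrak N}

\begin{document}

\title{Analytic normal forms for resonant vector fields in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct convergent, essentially unique normal forms for resonant germs of holomorphic vector fields in $\C^n$. We assume that the linear part and a leading resonant term span a pencil which meets the Poincar\'e domain. No arithmetic condition is put on the eigenvalues, and no invariant manifold is required to converge. The result covers generic one-resonant singularities of $\C^3$, saddle-nodes in all dimensions, and the doubly resonant saddle-nodes of the Painlev\'e equations.
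\end{abstract}
\maketitle

\section{Introduction and statement of the results}

A germ of a holomorphic vector field whose eigenvalues lie in an open half-plane bounded by a line through $0$ has a polynomial model, by the theorem of Poincar\'e and Dulac. The situation changes when the linear part has a monomial first integral. The formal normalization then usually diverges, and a formal class splits into infinitely many analytic ones. One would like an explicit family of \emph{convergent} vector fields which meets each analytic class once, up to finitely many parameters. Following \textsc{Sch\"afke} and \textsc{Teyssier}~\cite{ST}, we call its members normal forms.

In the plane the analytic invariants of resonant foliations were found by \textsc{Martinet} and \textsc{Ramis}~\cite{MR1,MR2}. Normal forms for saddle-nodes with a convergent center manifold are due to \textsc{\'Ecalle} and \textsc{Loray} for the lowest multiplicity (see~\cite{Lo}), and to~\cite{ST} in general. Their unfoldings are treated in~\cite{RT}. \'Ecalle's canonical synthesis~\cite{Ec2,Fa} selects a representative with prescribed invariants, without such a convergence assumption, once a large ``twist'' parameter is chosen. \textsc{Teyssier}~\cite{Te} used a twist to obtain explicit normal forms for resonant saddles. He also recalls that planar analytic normal forms were announced, without published proof, by \textsc{Bruno}.

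These constructions prescribe the Stokes phenomenon of the formal normalization. For $n\ge3$ that phenomenon is much less accessible, because small divisors may come together with resonances. Holomorphic invariants were studied by \'Ecalle~\cite{Ec1}. \textsc{Stolovitch}~\cite{St1} classified one-resonant germs by cocycles of sectorial maps, under hypotheses on the eigenvalues and on the resonant coefficients, and \textsc{Bittmann}~\cite{Bi} did so for doubly resonant saddle-nodes. See~\cite{CS} for recent work on maps. \textsc{Braaksma} and Stolovitch~\cite{BS} showed that the Gevrey order of the sectorial maps depends on the Diophantine type of the eigenvalues. We know of no earlier unique convergent normal form for these classes in dimension $n\geq 3$.

The present article gives one, by a method which uses neither sectors nor summation. It turns out that the arithmetic of the eigenvalues plays no role.

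\subsection{Statement of the results}

For $v\in\C^n$ put $E_v:=\sum_jv_jx_j\partial_j$. Holomorphic monomial vector fields are written $x^\gamma x_j\partial_j$ with $\gamma+e_j\in\N^n$, and we call such a $\gamma\in\Z^n$ an \textbf{exponent}. A \textbf{weight} is a linear form $w(\gamma)=\sum a_j\gamma_j$ with all $a_j>0$. The symbol $O(s)$ stands for a series of monomials of weight at least $s$. Given $\lambda,\mu\in\C^n$ we set
\[
\omega(\gamma):=\langle\lambda,\gamma\rangle,\qquad \nu(\gamma):=\langle\mu,\gamma\rangle .
\]
An exponent is \textbf{resonant} if $\omega(\gamma)=0$.

\begin{defn}
A germ $X$ is of \textbf{Poincar\'e type} if, for some coordinates and some weight,
\[
X=E_\lambda+uE_\mu+O(2),\qquad u=x^r,\quad r\in\N^n,\quad \omega(r)=0,\quad \nu(r)=w(r)=1,
\]
and
\begin{equation}\tag{P}
\omega\text{ and }\nu\text{ have no common zero in }\R_{\ge0}^n\setminus\{0\}.
\end{equation}
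\end{defn}

By the separation of convex sets, (P) means that the eigenvalues of some combination of $E_\lambda$ and $E_\mu$ all have positive real part. It forces $\nu(r)\ne0$, so that $\nu(r)=1$ is only a choice of scale. For fixed $\lambda$ it is an open condition on $\mu$, and it holds for $\mu$ proportional to $(1,\dots,1)$ whatever $\lambda$ is. The eigenvalues may thus be arbitrarily Liouvillean, and may have resonances other than $r$.

The data $(\lambda,\mu,r,w)$ determine two constants $A$ and $N$, given in Section~\ref{ss:central}. A polynomial change of coordinates removes the non-resonant monomials of weight less than $N+1$. The germ then belongs to
\[
\mathcal X:=\{X_*+f\ :\ f=O(N+1)\text{ convergent}\},\qquad X_*=E_\lambda+uE_\mu+X_2,
\]
where $X_2=O(2)$ is a resonant polynomial. We fix $X_*$ from now on. A germ of a biholomorphism $\id+O(N)$ is called \textbf{$N$-tangent}.

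\begin{defn}\label{d:normal}
Let $T(\nu):=|\nu|\exp(A\cos\arg\nu)$, with $T(0):=0$, and let $\sigma$ be a positive integer. We say that $\gamma$ is \textbf{slow} if
\[
T(\nu(\gamma))>\sigma|\omega(\gamma)|,
\]
and \textbf{fast} otherwise. A holomorphic monomial $x^\gamma x_j\partial_j$ of weight at least $N+1$ is \textbf{$\sigma$-normal} if $\gamma$ is slow and its quotient by $u$ either has a fast exponent or is not holomorphic.
\end{defn}

In other words, among the monomials $\xi,u\xi,u^2\xi,\dots$ with $\xi$ not divisible by $u$, we keep the first slow one. Finitely many of these sequences, all resonant, contribute nothing. We denote by $\NF_\sigma$ the set of series of $\sigma$-normal monomials lying in an explicit ball~\eqref{e:ball} of a weighted $\ell^1$ space. All its elements converge.

\begin{mainthm}
There exists $\sigma_0$ with the following properties.
\begin{enumerate}
\item Every $X\in\mathcal X$ is conjugate, by an $N$-tangent biholomorphism, to
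\[
X_*+R,\qquad R\in\NF_\sigma,
\]
for every $\sigma\ge\sigma(X)$. The bound $\sigma(X)\geq\sigma_0$ depends only on a polydisc where $X$ is holomorphic and on a bound for $X$ there. The series $R$ depends holomorphically on $X$.
\item Let $\sigma\ge\sigma_0$ and $R,\tilde R\in\NF_\sigma$. If $X_*+R$ and $X_*+\tilde R$ are conjugate by an $N$-tangent germ of a biholomorphism, then $R=\tilde R$.
\end{enumerate}
\end{mainthm}

Any conjugacy is the composition of a polynomial map of bounded degree with an $N$-tangent one, so only finitely many parameters are left. We identify them when $\lambda$ is \textbf{one-resonant}, which means that all resonant exponents are integer multiples of a single $r_0\in\N^n$. The weight is then taken proportional to the degree.

\begin{classthm}
Let $X$ have one-resonant linear part $E_\lambda$. Assume that the first non-zero resonant term $uE_\mu$ of its Poincar\'e--Dulac normal form satisfies \emph{(P)}. Then there is $\rho\in\C$ such that, for all large $\sigma$, the germ $X$ is analytically conjugate to
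\[
E_\lambda+(u+\rho u^2)E_\mu+R,\qquad R\in\NF_\sigma .
\]
For fixed $\rho$ and $\sigma\geq\sigma_0$, all these vector fields are formally conjugate. Two of them are analytically conjugate if and only if they are conjugate by a diagonal linear map which preserves $u$.
\end{classthm}

The proof of uniqueness also shows that small divisors cannot shrink the domain of a convergent conjugacy.

\begin{radthm}
Let $\mathcal B\subset\mathcal X$ be a set of vector fields which are holomorphic and uniformly bounded on a given polydisc. There is a neighborhood of $0$ to which every $N$-tangent conjugacy between two elements of $\mathcal B$ extends holomorphically.
\end{radthm}

\begin{rem}
\begin{enumerate}
\item As with the twist of~\cite{Ec2,Te}, the parameter $\sigma$ has to be taken large in terms of the germ.
\item Unfoldings reduce to the same forms, see Corollary~\ref{c:unfold}. Without (P) the Radius Theorem is false, see Section~\ref{ss:sharp}.
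\item We do not treat a first resonant term with $\nu(r)=0$. In the plane, every resonant foliation which is not formally linearizable has a generator of Poincar\'e type. However, for multiplicity $k>1$ our hypothesis excludes some of the formal temporal moduli allowed in~\cite{ST,Te}. The purpose of this article is the case $n\ge3$.
\end{enumerate}
\end{rem}

\subsection{Description of the techniques and outline of the article}

Up to a bounded matrix term, the bracket with $E_\lambda+uE_\mu$ multiplies a monomial of exponent $\gamma$ by $\omega(\gamma)+u\nu(\gamma)$. The formal theory divides by $\omega$ whenever it is non-zero, and this causes the divergence. We divide by the \emph{larger} of the two terms, at the scale $|u|\approx1/\sigma$. Each sequence $(u^m\xi)_m$ then leaves one monomial, at the place where dominance passes from $\omega$ to $u\nu$.

On a polydisc the two terms are nearly equal around that place, and division does not recover the derivative lost in the nonlinear equation. The new ingredient is a family of norms whose logarithmic weight is convex and has a \emph{corner} exactly there (Section~\ref{s:lin}). Convexity makes the space an algebra. The corner makes $|u|$ jump across the critical value, so that a full derivative is gained at the cost of a factor $\sigma^2$. A contraction then produces the normal form (Section~\ref{s:NF}). Uniqueness among all germs, and not only among small conjugacies, follows from a descending induction on $\sigma$ (Section~\ref{s:uniq}). Section~\ref{s:ex} contains examples.

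Monomial complements in weighted $\ell^1$ spaces come from Grauert's division theorem, see~\cite{HM}. The gain of a derivative is the ``big denominators'' property of~\cite{St2}. In the plane, monomial complements to the cohomological equation appear in \textsc{Elizarov}~\cite{El} and in~\cite{ST}.

\subsection{Notations and basic definitions}

\begin{itemize}
\item Vectors carry the $\ell^1$ norm. We often omit the argument $\gamma$ in $w,\omega,\nu$ and in $T=T(\nu(\gamma))$.
\item A vector field is written $h=\sum_\gamma x^\gamma E_{h_\gamma}$, where $h_\gamma$ belongs to $V_\gamma:=\operatorname{span}\{e_j:\gamma+e_j\in\N^n\}$. Notice that $V_\gamma\subset V_{\gamma+r}$.
\item Vector fields are also regarded as maps to $\C^n$. Then $\Psi^*X=Y$ means $D\Psi\cdot Y=X\circ\Psi$, and $[X,\phi]=D\phi\cdot X-DX\cdot\phi$. We have
\begin{equation}\label{e:bracket}
[x^\beta E_v,x^\gamma E_{v'}]=x^{\beta+\gamma}\bigl(\langle v,\gamma\rangle E_{v'}-\langle v',\beta\rangle E_v\bigr).
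\end{equation}
\item The constructions involve a constant $K\ge K_0$, and $\sigma$ is always large in terms of $K$. The letter $C$ denotes constants which depend on $X_*$ and $w$, but \emph{not} on $K$ or $\sigma$.
\end{itemize}

\section{The cohomological equation}\label{s:lin}

\subsection{Slow and fast exponents}\label{ss:central}

\begin{lem}\label{l:central}
There exist $\delta\in(0,\frac12]$ and $N$ such that every exponent with $w\ge N$ and $|\omega|\le\delta w$ satisfies
\[
|\nu|\ge\delta w,\qquad\cos\arg\nu\ge\delta-1 .
\]
\end{lem}

\begin{proof}
Otherwise there is a sequence of exponents with $w(\gamma)\to\infty$ for which $\gamma/w(\gamma)$ tends to some $\beta\in\R^n_{\ge0}\setminus\{0\}$ with $\omega(\beta)=0$ and $\nu(\beta)\in\R_{\le0}$. Then $\beta+|\nu(\beta)|r$ contradicts (P).
\end{proof}

We call these exponents \textbf{central}. Put
\[
A:=2/\delta,\qquad c:=\delta e^{-A}/4,\qquad b:=|\mu|\max_j r_j .
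\]
Enlarge $N$ so that $N\ge24$, $N>\max a_j$ and $\delta N\ge2b+2$. For $w\ge N$ the quantities $w$ and $|\gamma|$ are comparable, and the monomials vanish to order at least $2$ at the origin.

Set $\Theta_\sigma:=\max(\sigma|\omega|,T)$. Since $e^{-A}|\nu|\le T\le e^A|\nu|$, the lemma gives
\begin{equation}\label{e:Theta}
\Theta_\sigma\ge4cw\qquad\text{for all exponents with }w\ge N.
\end{equation}
With $\vartheta=\arg\nu$, the derivative of $T$ in the real direction is $e^{A\cos\vartheta}(\cos\vartheta+A\sin^2\vartheta)$. On the sector $\cos\vartheta\ge\delta-1$ it is at least $e^{-A}/2$, because there either $\cos\vartheta\ge\frac12$ or $\sin^2\vartheta\ge\delta$. This sector is stable under positive translations. Therefore
\begin{equation}\label{e:incr}
\gamma\text{ central}\quad\Longrightarrow\quad\gamma+r\text{ central and }T(\nu+1)-T(\nu)\ge2c .
\end{equation}

For large $\sigma$ two more facts hold. First, a slow exponent with $w\ge N$ is central, since $T\le Cw$. Hence $\gamma+r$ is slow as well. Second, among the finitely many exponents with $N\le w<N+1$, the slow ones are exactly the resonant ones.

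\subsection{Norms with a corner}

For $\gamma\in\Z^n$ define
\begin{equation}\label{e:W}
W_{\sigma,K}(\gamma):=\sigma^{-w}\exp\bigl(A|\nu|+\kappa\,(\Theta_\sigma-cw)\bigr),\qquad\kappa:=K/\sigma ,
\end{equation}
and for a vector field $h$ put
\[
\|h\|_{\sigma,K}:=\sum_\gamma|h_\gamma|\,W_{\sigma,K}(\gamma),\qquad\|h\|'_{\sigma,K}:=\sum_\gamma|\gamma|\,|h_\gamma|\,W_{\sigma,K}(\gamma).
\]
The same formulas define norms on Laurent series. We drop the indices when they are $\sigma,K$.

\begin{lem}\label{l:W}
If $K_0$ is large enough, $K\ge K_0$, and $\sigma$ is large in terms of $K$, then:
\begin{enumerate}
\item $W(\beta+\gamma)\le W(\beta)W(\gamma)$ on $\Z^n$.
\item For exponents with $w\ge N$, the number $W_{\sigma,K}(\gamma)$ increases with $K$, and $\sigma^{-w}\le W_{\sigma,K}(\gamma)\le(C_K/\sigma)^w$ for some $C_K$ independent of $\sigma$.
\item $W_{\tau,K}(\gamma)\le(\sigma/\tau)^{w/2}\,W_{\sigma,K}(\gamma)$ if $\tau\ge\sigma$ and $w\ge0$.
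\item $e^{|\gamma|/\sigma}\,W_{\sigma,K}(\gamma)\le2\,W_{\sigma+1,3K}(\gamma)$ for every exponent.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A function $|\nu|\,t(\arg\nu)$ is convex on $\C$ when $t+t''\ge0$. Hence $A|\nu|+\kappa T(\nu)$ is convex for small $\kappa$. Up to a linear form, $\log W$ is the maximum of this function and of $A|\nu|+\kappa\sigma|\omega|$. It is thus convex and positively homogeneous on $\R^n$, hence subadditive.

For (2) and (3), use~\eqref{e:Theta} and the expression
\[
\log W_{\sigma,K}=A|\nu|+K\max(|\omega|,T/\sigma)-w\,(\log\sigma+cK/\sigma).
\]
The derivative of $\log\sigma+cK/\sigma$ is at least $1/(2\sigma)$ once $\sigma\ge2cK$.

(4) We have $\frac{3K}{\sigma+1}\ge\frac{2K}\sigma$ and $\Theta_{\sigma+1}\ge\Theta_\sigma$. If $w\ge N$ then~\eqref{e:Theta} gives
\[
\log W_{\sigma+1,3K}-\log W_{\sigma,K}\ge(3cK-1)\,w/\sigma\ge|\gamma|/\sigma
\]
for $K_0$ large. For the finitely many other exponents, the same difference is bounded below by a quantity tending to $0$ as $\sigma\to\infty$.
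\end{proof}

By~(1), the Laurent series of finite norm form a Banach algebra, in which $\|pq\|'\le\|p\|'\|q\|+\|p\|\|q\|'$. By~(2), a vector field of finite norm converges on the polydisc $\{|x_j|<\sigma^{-a_j}\}$. Conversely, (2) and Cauchy's inequalities show that a convergent $f=O(s)$ with $s\ge N$ satisfies
\begin{equation}\label{e:germ}
\|f\|_{\sigma,K}\le\mathrm{const}\cdot\sigma^{-s}\qquad\text{for large }\sigma .
\end{equation}
Both the constant and the meaning of ``large'' depend only on $K$, on a polydisc of convergence and on a bound for $f$ there.

\subsection{Division by the dominant term}

Let $L\phi:=[E_\lambda+uE_\mu,\phi]$. By~\eqref{e:bracket},
\begin{equation}\label{e:L}
(L\phi)_\gamma=\omega(\gamma)\phi_\gamma+B_{\gamma-r}\phi_{\gamma-r},\qquad B_\gamma v:=\nu(\gamma)v-\langle r,v\rangle\mu .
\end{equation}
The operator $B_\gamma-\nu(\gamma)$ has norm at most $b$, and $\|L\phi\|\le C\|\phi\|'$.

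Let $\mathcal U$ be the space of vector fields $\phi=O(N)$ with $\|\phi\|'<\infty$ whose terms of weight less than $N+1$ are resonant. Then $L\phi=O(N+1)$ for $\phi\in\mathcal U$. Let $\mathcal G$ be the space of vector fields of finite norm whose monomials are either $\sigma$-normal or of weight less than $N+1$.

\begin{prop}\label{p:lin}
Every vector field $h$ of finite norm can be written in a unique way as $h=L\phi+g$ with $\phi\in\mathcal U$ and $g\in\mathcal G$. Moreover
\[
\|\phi\|'+\|g\|\le C_0\,K^{-1}\sigma^2\,\|h\|,
\]
where $C_0$ depends neither on $K$ nor on $\sigma$.
\end{prop}

\begin{proof}
The terms of $h$ of weight less than $N+1$ must go into $g$, so we assume $h=O(N+1)$. The exponents of weight at least $N$ split into \emph{strings} $\gamma_m=\gamma_0+mr$, $m\ge0$, which $L$ preserves. We fix one string and index everything by $m$. The number $\omega$ is constant along it. By Section~\ref{ss:central} there is $s\ge0$ such that $\gamma_m$ is slow exactly for $m\ge s$.

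Let $\pi_m$ be the coordinate projection onto $V_m$. In view of Definition~\ref{d:normal}, the condition $h-L\phi\in\mathcal G$ reads
\begin{align}
\omega\phi_m&=h_m-B_{m-1}\phi_{m-1}&&(0\le m<s),\quad\phi_{-1}:=0,\label{e:fwd}\\
\pi_mB_m\phi_m&=\pi_m(h_{m+1}-\omega\phi_{m+1})&&(m\ge s).\label{e:bwd}
\end{align}
If $w(\gamma_0)<N+1$ then $h_0=0$, and either $\omega=0$ or~\eqref{e:fwd} says that $\phi_0=0$. This is the condition defining $\mathcal U$. In~\eqref{e:fwd} we have $\omega\ne0$ by~\eqref{e:Theta}. In~\eqref{e:bwd} the operator $\pi_mB_m$ is invertible on $V_m$, with inverse of norm at most $(|\nu_m|-b)^{-1}$.

Define
\[
t_m:=\begin{cases}|\omega|\,W_m\,|\phi_m|&(m<s),\\(|\nu_m|-b)\,W_{m+1}\,|\phi_m|&(m\ge s),\end{cases}
\qquad
q_m:=\begin{cases}\dfrac{(|\nu_m|+b)W_{m+1}}{|\omega|\,W_m}&(m\le s-2),\\[2ex]\dfrac{|\omega|\,W_m}{(|\nu_m|-b)W_{m+1}}&(m\ge s).\end{cases}
\]
The two recurrences give
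\begin{equation}\label{e:t}
t_m\le|h_m|W_m+q_{m-1}t_{m-1}\quad(m<s),\qquad t_m\le|h_{m+1}|W_{m+1}+q_{m+1}t_{m+1}\quad(m\ge s),
\end{equation}
with $t_{-1}:=0$.

\emph{Claim: a product of $l$ distinct factors $q_m$ is at most $Ce^{-c\kappa l}$.}

Formula~\eqref{e:W} yields
\[
\frac{W_{m+1}}{W_m}=\frac1\sigma\exp\bigl(A(|\nu_m+1|-|\nu_m|)+\kappa\Delta_m\bigr),\qquad\Delta_m:=\Theta_\sigma(\gamma_{m+1})-\Theta_\sigma(\gamma_m)-c .
\]
Here $\Delta_m=-c$ for $m\le s-2$, whereas $\Delta_m\ge c$ for $m\ge s$ by~\eqref{e:incr}. This change of sign is the effect of the corner.

If $\gamma_m$ is not central then it is fast and $|\omega|>\delta w$, so that $q_m\le C/\sigma\le e^{-c\kappa}$. If it is central then $|\nu_m|\ge2b+2$, and $|\nu_m+1|-|\nu_m|$ differs from $\cos\arg\nu_m$ by at most $C/|\nu_m|$. Hence
\[
q_m\le e^{-c\kappa}\,\frac{\min(T_m,\sigma|\omega|)}{\max(T_m,\sigma|\omega|)}\Bigl(1+\frac C{|\nu_m|}\Bigr)\le e^{-c\kappa}\,\frac{\min(T_m,\sigma|\omega|)+C_1}{\max(T_m,\sigma|\omega|)},
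\]
where $C_1:=Ce^A$. So $q_m\le Ce^{-c\kappa}$ always, and $q_m\le e^{-c\kappa}$ unless $\bigl|T_m-\sigma|\omega|\bigr|\le C_1$. By~\eqref{e:incr} this exception occurs for at most $1+C_1/c$ central values of $m$. The claim follows.

If $\|\phi\|'<\infty$ then $t_m\to0$. Iterating~\eqref{e:t} and summing geometric series, we get
\[
\sum_mt_m\le\frac C\kappa\sum_m|h_m|W_m .
\]
On the other hand $|\gamma_m|\,|\phi_m|W_m\le C\sigma t_m$. For $m<s$ this comes from $\sigma|\omega|\ge4cw$. For $m\ge s$ it comes from $|\nu_m|-b\ge\delta w/2$ and $W_{m+1}\ge e^{-A}W_m/\sigma$. Summing over all strings gives $\|\phi\|'\le C\sigma^2K^{-1}\|h\|$, and the bound for $g=h-L\phi$ follows.

This a priori estimate proves uniqueness. If $h$ is a polynomial, we solve~\eqref{e:fwd} upwards, and~\eqref{e:bwd} downwards starting from $\phi_m=0$ for large $m$. Existence in general follows by density.
\end{proof}

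\section{Construction of the normal form}\label{s:NF}

Write $\phi=\sum\phi_jx_j\partial_j$, where the $\phi_j$ are Laurent series. If $\phi=O(N)$, each coefficient of a composition $f\circ(\id+\phi)$ is a finite sum.

\begin{lem}\label{l:comp}
Let $\phi,\tilde\phi=O(N)$ satisfy $\|\phi\|',\|\tilde\phi\|'\le\sigma^{-2}$, and let $\varepsilon:=\|f\|_{\sigma+1,3K}$. Then
\[
\|f\circ(\id+\phi)\|'\le C\sigma\varepsilon,\qquad\|f\circ(\id+\phi)-f\circ(\id+\tilde\phi)\|\le C\sigma\varepsilon\,\|\phi-\tilde\phi\| .
\]
\end{lem}

\begin{proof}
Composition multiplies the monomial $x^\gamma x_j\partial_j$ by $\prod_i(1+\phi_i)^{\alpha_i}$, where $\alpha=\gamma+e_j\in\N^n$. In the Banach algebra, its contributions to the two left-hand sides are bounded by
\[
2(|\gamma|+1)(1+\sigma^{-2})^{|\gamma|+1}\,W(\gamma)\le C\sigma e^{|\gamma|/\sigma}\,W(\gamma),
\]
with an extra factor $\|\phi-\tilde\phi\|$ in the second case. We conclude by Lemma~\ref{l:W}(4).
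\end{proof}

\begin{prop}\label{p:NF}
If $K_0$ is large enough, the following holds for $K\ge K_0$ and $\sigma$ large in terms of $K$. Let $\varepsilon:=\|f\|_{\sigma+1,3K}\le\sigma^{-6}$. There exist $\phi\in\mathcal U$ and $g\in\mathcal G$ such that
\begin{equation}\label{e:conj}
(\id+\phi)^*(X_*+f)=X_*+g,\qquad\|\phi\|'+\|g\|\le\sigma^2\varepsilon .
\end{equation}
They have the following properties.
\begin{enumerate}
\item Any solution in $\mathcal U\times\mathcal G$ of the conjugacy equation with $\|\phi\|'+\|g\|\le\sigma^{-6}$ coincides with this one.
\item The pair $(\phi,g)$ depends holomorphically on $f$. If $f=O(N+1)$, then $g$ contains only $\sigma$-normal monomials.
\item Let $\Lambda$ be a diagonal linear map preserving $u$ and $X_*$. If both $f$ and $\Lambda^*f$ satisfy the hypothesis, then the series $g$ attached to $\Lambda^*f$ is $\Lambda^*g$.
\end{enumerate}
\end{prop}

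\begin{proof}
Put $Q(\phi):=X_*\circ(\id+\phi)-X_*-DX_*\cdot\phi$, a polynomial in $\phi$ of order at least two. The conjugacy equation is
\[
L\phi+g=f\circ(\id+\phi)+Q(\phi)-D\phi\cdot g-[X_2,\phi].
\]
Take $h=L\phi+g$ as the unknown, so that $(\phi,g)$ is the linear function of $h$ given by Proposition~\ref{p:lin}. Call $\mathcal F(h)$ the right-hand side. We take $K_0\ge4C_0$. On the ball $\|h\|\le\sigma^{-5}$ we then have $\|\phi\|'+\|g\|\le\sigma^{-3}$.

We bound the Lipschitz constants of the four terms of $\mathcal F$ on this ball.
\begin{itemize}
\item For the first, Lemma~\ref{l:comp} gives $C\sigma\varepsilon\cdot\sigma^2\le C\sigma^{-3}$.
\item The monomials of $X_*$ are resonant. As $\kappa\le1$, each of them has norm at most $C\sigma^{-w}$. So the constant for $Q$ is at most $C\sigma^{-3}\sigma^2$.
\item Since $\|D\phi\cdot g\|\le C\|\phi\|'\|g\|$, the constant for the third term is also at most $C\sigma^{-3}\sigma^2$.
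\item By~\eqref{e:bracket} and $X_2=O(2)$ we have $\|[X_2,\phi]\|\le C\sigma^{-2}\|\phi\|'\le CC_0K^{-1}\|h\|$.
\end{itemize}
Choosing first $K_0$ and then $\sigma$ large, we make $\mathcal F$ a $\frac12$-contraction. Now $\mathcal F(0)=f$ has norm at most $2\varepsilon$ by Lemma~\ref{l:W}(4). Hence $\mathcal F$ preserves the ball and has a unique fixed point there, of norm at most $4\varepsilon$. This proves~\eqref{e:conj}.

A solution as in~(1) gives a fixed point $h=L\phi+g$ of norm at most $C\sigma^{-6}\le\sigma^{-5}$, whence~(1).

The fixed point is the uniform limit of the iterates $\mathcal F^l(0)$. These are holomorphic in $f$, and they are $O(N+1)$ when $f$ is. This gives~(2).

Finally, $\Lambda^*$ acts by a scalar on each string, so it commutes with the decomposition of Proposition~\ref{p:lin}. It also commutes with the formal operations defining $\mathcal F$. The iterates for $\Lambda^*f$ are therefore the images of those for $f$, which gives~(3).
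\end{proof}

We now fix $K_0$, and choose $\sigma_0$ so that all the above applies for $\sigma\ge\sigma_0$ and $K\in\{K_0,3K_0,9K_0\}$. We set
\begin{equation}\label{e:ball}
\NF_\sigma:=\bigl\{\text{series $R$ of $\sigma$-normal monomials with }\|R\|_{\sigma,9K_0}<\sigma^{-12}\bigr\}.
\end{equation}

\begin{proof}[Proof of part (1) of the Main Theorem]
Let $X=X_*+f\in\mathcal X$. By~\eqref{e:germ}, Proposition~\ref{p:NF} applies with $K=9K_0$ for all large $\sigma$. It gives an $N$-tangent conjugacy to $X_*+R$, where $R$ is $\sigma$-normal, is holomorphic in $f$, and satisfies $\|R\|_{\sigma,9K_0}\le\mathrm{const}\cdot\sigma^{1-N}$. Since $N\ge24$, we have $R\in\NF_\sigma$ for large $\sigma$.
\end{proof}

\begin{cor}\label{c:unfold}
Let $(X_t)_{t\in(\C^p,0)}$ be a holomorphic unfolding of $X_0\in\mathcal X$, and let $\sigma$ be large. For small $t$, a family of biholomorphisms, holomorphic in $t$, conjugates $X_t$ to $X_*+P_t+R_t$. Here $P_t$ is a polynomial whose monomials have weight less than $N+1$, and $R_t$ is a convergent series of $\sigma$-normal monomials.
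\end{cor}

\begin{proof}
For large $\sigma$, the map $t\mapsto X_t-X_*$ is holomorphic near $t=0$ for the norm $\|\cdot\|_{\sigma+1,3K_0}$. Its value at $0$ has norm less than $\sigma^{-6}$. Proposition~\ref{p:NF} allows terms of low weight in $f$, so it applies for small $t$.
\end{proof}

\section{Uniqueness}\label{s:uniq}

A conjugacy between two normal forms is only a germ, and need not be small in our norms. It becomes small when $\sigma$ is replaced by a much larger integer $\tau$. We shall bring $\tau$ back to $\sigma$, one unit at a time.

\subsection{Changing the parameter}

Let $\sigma\ge\sigma_0$. We say that $X=X_*+f\in\mathcal X$ is \textbf{$\sigma$-admissible} if $\|f\|_{\sigma,9K_0}\le\sigma^{-12}$. Every element of $\mathcal X$ is admissible for large $\sigma$, by~\eqref{e:germ}. Since $N\ge24$, Lemma~\ref{l:W}(3) shows that a $\sigma$-admissible germ is $\tau$-admissible for all $\tau\ge\sigma$.

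For such a $\tau$, Proposition~\ref{p:NF} with $K=3K_0$ provides $\Psi_\tau=\id+\phi_\tau$ and $R_\tau=R_\tau(X)$ such that
\begin{equation}\label{e:small}
\Psi_\tau^*X=X_*+R_\tau,\qquad\|\phi_\tau\|'_{\tau,3K_0}+\|R_\tau\|_{\tau,3K_0}\le\tau^{-10}.
\end{equation}
The norms increase with $K$. So this is also the solution given by the proposition for $K=K_0$, and it enjoys the uniqueness property~(1) for the norms of index $(\tau,K_0)$.

\begin{lem}\label{l:descent}
Let $X$ be $\tau$-admissible. Then $X_*+R_{\tau+1}$ satisfies the hypothesis of Proposition~\ref{p:NF} for the parameters $(\tau,K_0)$. If $\Xi=\id+\xi$ and $g$ form the resulting solution, then
\[
R_\tau=g,\qquad\Psi_\tau=\Psi_{\tau+1}\circ\Xi .
\]
\end{lem}

\begin{proof}
By~\eqref{e:small} we have $\|R_{\tau+1}\|_{\tau+1,3K_0}\le\tau^{-10}$. So the proposition applies, and $\|\xi\|'+\|g\|\le\tau^{-8}$ for the norms of index $(\tau,K_0)$. The map
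\[
\Psi_{\tau+1}\circ\Xi=\id+\xi+\phi_{\tau+1}\circ\Xi
\]
conjugates $X$ to $X_*+g$, and $\|\phi_{\tau+1}\circ\Xi\|'\le C\tau^{-9}$ by Lemma~\ref{l:comp}. Its terms of weight less than $N+1$ are those of $\id+\xi+\phi_{\tau+1}$, and are resonant. Since $\tau^{-8}+C\tau^{-9}\le\tau^{-6}$ (increase $\sigma_0$ if needed), the uniqueness property applies.
\end{proof}

The point of the lemma is that $R_\tau$ and $\Xi$ depend on $X$ only through $R_{\tau+1}$.

\begin{prop}\label{p:uniq}
Let $X$ and $\tilde X$ be $\sigma$-admissible, and let $\Phi$ be an $N$-tangent germ.
\begin{enumerate}
\item If $\Phi^*X=\tilde X$, then $R_\sigma(X)=R_\sigma(\tilde X)$ and $\Psi_\sigma=\Phi\circ\tilde\Psi_\sigma$.
\item If $\Phi^*\Lambda^*X=\tilde X$, where $\Lambda$ is diagonal and preserves $u$ and $X_*$, then $R_\sigma(\tilde X)=\Lambda^*R_\sigma(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Write $\Phi=\id+\chi$. In weights less than $N+1$, the equation $\Phi^*X=\tilde X$ says that $[E_\lambda,\chi]=0$. So these terms of $\chi$ are resonant.

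By~\eqref{e:germ}, we have $\|\chi\|_{\tau+1,3K_0}\le\tau^{-10}$ for large $\tau$. The map $\Phi\circ\tilde\Psi_\tau$ conjugates $X$ to $X_*+R_\tau(\tilde X)$, and by Lemma~\ref{l:comp} it is small enough for the uniqueness property to apply. Thus both equalities hold with $\tau$ in place of $\sigma$. Lemma~\ref{l:descent} carries them from $\tau+1$ to $\tau$, for every $\tau\ge\sigma$.

(2) For large $\tau$ the germ $\Lambda^*X$ is $\tau$-admissible. Part~(1) and Proposition~\ref{p:NF}(3) give $R_\tau(\tilde X)=R_\tau(\Lambda^*X)=\Lambda^*R_\tau(X)$.

Assume that $R_{\tau+1}(\tilde X)=\Lambda^*R_{\tau+1}(X)$ for some $\tau\ge\sigma$. By Lemma~\ref{l:descent}, both $R_{\tau+1}(X)$ and $R_{\tau+1}(\tilde X)$ satisfy the hypothesis of Proposition~\ref{p:NF} for $(\tau,K_0)$. Property~(3) of that proposition and the same lemma give $R_\tau(\tilde X)=\Lambda^*R_\tau(X)$. We conclude by descending induction.
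\end{proof}

\begin{proof}[Proof of part (2) of the Main Theorem]
If $R\in\NF_\sigma$ then $X_*+R$ is $\sigma$-admissible. The pair $(\id,R)$ is a small solution of its conjugacy equation, so $R_\sigma(X_*+R)=R$. Now apply Proposition~\ref{p:uniq}(1).
\end{proof}

\begin{proof}[Proof of the Radius Theorem]
By~\eqref{e:germ}, all elements of $\mathcal B$ are $\sigma$-admissible for a common $\sigma$. By Proposition~\ref{p:uniq}(1), an $N$-tangent conjugacy between two of them equals $\Psi_\sigma\circ\tilde\Psi_\sigma^{-1}$. Use the coordinates $\sigma^{a_j}x_j$. By~\eqref{e:small} and Lemma~\ref{l:W}(2), the maps $\Psi_\sigma$ and $\tilde\Psi_\sigma$ are holomorphic on the unit polydisc, and their differentials there are within $C\sigma^{-10}$ of the identity. So $\Psi_\sigma\circ\tilde\Psi_\sigma^{-1}$ is holomorphic on the polydisc of radius $\frac12$.
\end{proof}

\subsection{The one-resonant case}

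We prove the Classification Theorem. The resonant exponents of positive weight have the form $\gamma=sr$ with $s=w(\gamma)=\nu(\gamma)$. For these, the operator $B_\gamma$ of~\eqref{e:L} has eigenvalue $s$ on $\{v:\langle r,v\rangle=0\}$ and eigenvalue $s-1$ on $\C\mu$. It is therefore invertible unless $s=1$, in which case $\C\mu$ is both its kernel and a complement to its image.

Starting from a Poincar\'e--Dulac normal form, we can thus remove one after the other all terms of weight greater than $1$, except a multiple of $u^2E_\mu$. This gives the formal normal form $X_*=E_\lambda+(u+\rho u^2)E_\mu$, and shows that every element of $\mathcal X$ is formally conjugate to $X_*$. Truncating the formal conjugacy brings $X$ into $\mathcal X$, and the Main Theorem provides the normal form.

Now let $\Phi$ be any germ of a biholomorphism with $\Phi^*X=\tilde X$, where $X=X_*+R$ and $\tilde X=X_*+\tilde R$ are two normal forms. Modulo $O(N+1)$, both have semisimple part $E_\lambda$. By uniqueness of the Jordan decomposition on jets, $\Phi$ preserves $E_\lambda$ modulo $O(N+1)$. The $\lambda_j$ are distinct, because $e_i-e_j$ is not resonant. Hence $\Phi=\Lambda_0\circ\Phi_0$, where $\Lambda_0$ is diagonal, $\Phi_0$ is tangent to the identity, and $\Phi_0$ is resonant modulo $O(N+1)$. Comparing the terms of weight $1$ shows that $u\circ\Lambda_0=u$, so that $\Lambda_0$ preserves $X_*$.

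Suppose that the lowest term $\xi$ of $\Phi_0-\id$ has weight $s<N$. In weight $s+1$ the conjugacy equation gives $[uE_\mu,\xi]=0$. Hence $s=1$ and $\xi=t\,uE_\mu$ for some $t\in\C$.

In that case replace $\Phi$ by $\exp(-tX)\circ\Phi$, which is again a conjugacy. Up to terms of weight greater than $1$ we have $\exp(-tX)=\exp(-tE_\lambda)\circ(\id-t\,uE_\mu)$. So the new map has no non-linear term of weight at most $1$. By the preceding paragraph, it has none of weight less than $N$.

In all cases we obtain $\tilde X=\Phi_1^*\Lambda^*X$, where $\Phi_1$ is $N$-tangent and $\Lambda$ is diagonal and preserves $u$. Proposition~\ref{p:uniq}(2) gives $\tilde R=\Lambda^*R$. The converse is clear. \qed

\section{Explicit examples and computations}\label{s:ex}

\subsection{Saddle-nodes}

Consider
\[
X=x^2\partial_x+\sum_{j=1}^{n-1}(\lambda_j+\mu_jx)\,y_j\partial_{y_j}+O(2),\qquad u=x .
\]
Condition (P) says that $\sum\beta_j\mu_j\notin\R_{\le0}$ whenever $\beta\in\R^{n-1}_{\ge0}\setminus\{0\}$ satisfies $\sum\beta_j\lambda_j=0$. It is void if the $\lambda_j$ lie in the Poincar\'e domain. Otherwise it holds, for instance, when all the $\mu_j$ have positive real part. We assume the convergence of neither the center manifold nor the formal invariant hypersurface tangent to $\{x=0\}$.

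Up to finitely many exceptions, the normal form contains each of $y^\alpha\partial_x$ and $y^\alpha\partial_{y_j}$ once, multiplied by a prescribed power of $x$. For $n=2$ and $\lambda_1=1$, the power attached to $y^{d+1}\partial_y$ is close to $\sigma e^{-A}d$. This is the pattern of the series in $x^\sigma y$ found in~\cite{ST}.

\subsection{Dimension three}

Let $n=3$ and let $\lambda$ be one-resonant. The kernel of $\omega$ in $\R^3$ is the line $\R r$, unless $\lambda$ is a complex multiple of a real vector, in which case it is a plane. In the first case (P) reduces to $\nu(r)\ne0$. In the second, with $\nu(r)=1$, it holds as soon as $\nu$ takes a non-real value on that plane. So for \emph{every} one-resonant spectrum in $\C^3$, the Classification Theorem applies to an open and dense set of finite jets.

Next let $\lambda=(0,1,-1)$, with coordinates $(x,y_1,y_2)$. The Poincar\'e--Dulac normal form involves both $x$ and $y_1y_2$. Assume that its term $x^2\partial_x$ has coefficient $1$, and let $\mu_j$ be the coefficient of $xy_j\partial_{y_j}$. With the weights $(1,2,2)$, all other non-linear resonant terms are $O(2)$. The germ is therefore of Poincar\'e type as soon as
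\[
\mu_1+\mu_2\notin\R_{\le0}.
\]
This includes the doubly resonant saddle-nodes classified in~\cite{Bi}, for which $\operatorname{Re}(\mu_1+\mu_2)>0$. In particular it includes those of the Painlev\'e equations, for which $\mu_1+\mu_2=1$.

\subsection{Computing the coefficients}

The proof is an explicit scheme. The iterates $\mathcal F^l(0)$ approximate the fixed point within $2^{2-l}\varepsilon$, and each step amounts to the recurrences~\eqref{e:fwd} and~\eqref{e:bwd}.

These can be solved in closed form on a string with $\gamma_0$ fast, in a direction $v\in V_0$ with $\langle r,v\rangle=0$. Indeed $L(x^{\gamma_m}E_v)=(\omega x^{\gamma_m}+\nu_mx^{\gamma_{m+1}})E_v$. So the remainder of $\sum_mh_mx^{\gamma_m}E_v=O(N+1)$, with scalar $h_m$, is
\[
\Bigl(\sum_mh_m\,(-\omega)^{m-s}\,\frac{\Gamma(\nu_s)}{\Gamma(\nu_m)}\Bigr)\,x^{\gamma_s}E_v .
\]
For planar saddle-nodes one recognizes, up to normalization, the periods computed in~\cite{El,ST}.

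\subsection{The role of condition (P)}\label{ss:sharp}

Let $\theta>0$ be an irrational number admitting approximations $p/q$ for which $\omega:=p-\theta q$ satisfies $|\omega|^{1/(p+q)}\to0$. Put
\[
X_*=x^2\partial_x+y_1\partial_{y_1}-\theta y_2\partial_{y_2},\qquad X_{p,q}=X_*+y_1^py_2^q\,y_1\partial_{y_1}.
\]
Here $\mu=(1,0,0)$ and (P) fails. The fields $X_{p,q}$ are uniformly bounded on the unit polydisc. Each of them is transformed into $X_*$ by replacing the coordinate $y_1$ with
\[
y_1\bigl(1+p\,y_1^py_2^q/\omega\bigr)^{-1/p}.
\]
These maps are tangent to the identity to arbitrarily high order, and their singularities accumulate at the origin. So the conclusion of the Radius Theorem fails. It holds, with the same $\theta$, as soon as $\mu$ is replaced by $(1,\eta,\eta)$ with $\eta\notin\R_{\le0}$.

\end{document}
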